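\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ad}{\operatorname{Ad}}
\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}{{\sc Corollary}}[section]
\newtheorem{lem}[cor]{{\sc Lemma}}
\newtheorem{defn}[cor]{{\sc Definition}}
\theoremstyle{remark}
\newtheorem{rem}[cor]{Remark}
\numberwithin{equation}{section}

\title[Triple product bounds]{Phase space concentration and subconvexity for triple products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the central value of the triple product $L$-function of three Hecke--Maass cusp forms for $SL_2(\Z)$, uniformly in all three spectral parameters. The bound is subconvex once every $|t_1\pm t_2\pm t_3|$ exceeds a fixed positive power of the largest parameter, and it has the Burgess exponent $3/16$ when the conductor does not drop. The proof controls the triple period by the concentration of Wigner distributions, and it gives a weaker saving on every closed hyperbolic surface.
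\end{abstract}
\maketitle

\section{Introduction}

Let $\phi_1,\phi_2,\phi_3$ be Hecke--Maass cusp forms for $SL_2(\Z)$, of any parities, with
\begin{equation}\label{e:eig}
-\Delta\phi_j=(\tfrac14+t_j^2)\phi_j,\qquad \|\phi_j\|_{L^2}=1,\qquad 1\le t_1\le t_2\le t_3=:T.
\end{equation}
Put
$$\alpha=t_1+t_2-t_3,\qquad \beta=t_2+t_3-t_1,\qquad \gamma=t_1+t_3-t_2,\qquad B=\max(1,|\alpha|).$$
Then $B\le\gamma\le\beta$, $t_1\le\gamma$ and $T\le\beta\le 2T$. The degree eight $L$-function $L(s,\phi_1\times\phi_2\times\phi_3)$ has analytic conductor $Q\asymp T^4\gamma^2B^2$, and the convexity bound is
\begin{equation}\label{e:convex}
L(\tfrac12,\phi_1\times\phi_2\times\phi_3)\lesssim_\ep Q^{1/4+\ep}.
\end{equation}
The subconvexity problem asks for a power saving in \eqref{e:convex}. Strong savings are known when two of the forms are fixed \cite{BR10,BJN}. Here we treat the problem with all three forms varying.

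\begin{theo}\label{t:hecke}
For all Hecke--Maass cusp forms as in \eqref{e:eig} and all $\ep>0$,
$$L(\tfrac12,\phi_1\times\phi_2\times\phi_3)\lesssim_\ep T^{1+\ep}\gamma^{1/2}\lesssim\frac{Q^{1/4+\ep}}{(1+|t_1+t_2-t_3|)^{1/2}}.$$
In particular, if $|t_1+t_2-t_3|\gtrsim T^{\delta}$ with $0<\delta\le1$, the central value is $O(Q^{1/4-\delta/16+\ep})$. For $\delta=1$ this is $O(Q^{3/16+\ep})$.
\end{theo}

\begin{cor}\label{c:cubic}
For the same forms, $|\int\phi_1\phi_2\phi_3|\lesssim_\ep T^\ep B^{-1/4}$, where the integral is over the modular surface. In particular $|\int\phi_3^3|\lesssim_\ep T^{-1/4+\ep}$.
\end{cor}

Part of the saving needs no arithmetic. The gamma factor relating triple integrals to central values is
\begin{equation}\label{e:gamma}
\mc G=\frac{\prod_{\pm,\pm}|\Gamma(\frac14+\frac i2(t_3\pm t_1\pm t_2))|^2}{\prod_j|\Gamma(\frac12+it_j)|^2}\asymp\frac{e^{-\pi\max(0,-\alpha)}}{T(\gamma B)^{1/2}}.
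\end{equation}

\begin{theo}\label{t:compact}
Let $\Sigma$ be a closed orientable hyperbolic surface, and let $\phi_1,\phi_2,\phi_3$ satisfy \eqref{e:eig} on $\Sigma$. Then
$$\mc G^{-1}\Big|\int_\Sigma\phi_1\phi_2\phi_3\Big|^2\lesssim_{\Sigma,\ep}T^{4/3+\ep}\gamma^{2/3}B^{-1/3}.$$
If $B\gtrsim T$, this is $O(T^{5/3+\ep})$, whereas convexity corresponds to $T^2$.
\end{theo}

Both theorems come from one inequality for functions on the line. To state it we need a measure of concentration in phase space.

\begin{defn}
For $f\in L^2(\R)$ and $M,N\ge1$, the \emph{concentration of $f$ at resolution $M$} is
$$\mc C_N(f;M)=\Big(N\int_{|\tau|\le M/N}\int_{|\xi|\le M}\Big|\int f(x)\overline{f(x-\tau)}e^{-ix\xi}\,dx\Big|^2d\xi\,d\tau\Big)^{1/2}.$$
\end{defn}

Up to a constant, this is the $L^2$ norm of the Wigner distribution of $f$, with semiclassical parameter $1/N$, after frequencies above $M$ have been removed. So it examines at scale $1/M$ the object whose weak limits are defect measures. Plancherel's theorem gives
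\begin{equation}\label{e:moyal}
\mc C_N(f;M)\le(2\pi N)^{1/2}\|f\|^2.
\end{equation}
Here and below, unlabelled norms are $L^2$ norms or $L^2$ operator norms.

Let $c_0\in(0,\frac1{10}]$ be the absolute constant chosen in Section~\ref{s:further}. Fix $\kappa\in C_c^\infty((-c_0,c_0))$ with $\kappa\ge0$ and $\kappa(0)>0$. Set $\rho=(B/\gamma)^{1/2}\le 1$ and
\begin{equation}\label{e:V}
\begin{aligned}
S(x,y,z)&=\alpha\log|x-y|+\beta\log|z-y|+\gamma\log|z-x|,\\
V(x,y,z)&=\rho^{-1/2}\kappa(x)\,\kappa\Big(\frac{x-y}{\rho}-1\Big)\kappa(z-2)\,e^{iS(x,y,z)},\\
\mc T(f_1,f_2,f_3)&=\iiint V(x,y,z)f_1(x)f_2(y)f_3(z)\,dx\,dy\,dz.
\end{aligned}
\end{equation}

\begin{theo}\label{t:main}
For all real $1\le t_1\le t_2\le t_3=T$, all $\ep>0$ and all $f_1,f_2,f_3\in L^2(\R)$,
$$|\mc T(f_1,f_2,f_3)|^2\lesssim_\ep\frac{T^\ep\|f_3\|^2}{\beta\gamma}\sup_{1\le M\le\gamma\rho}E(M)+T^{-100}\prod_j\|f_j\|^2,$$
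where
\begin{equation}\label{e:E}
E(M)=\min\Big\{\frac M\rho\|f_1\|^2\|f_2\|^2,\ \frac{\mc C_\gamma(f_1;T^\ep M)\,\mc C_\beta(f_2;T^\ep M)}{(M\rho)^{1/2}}\Big\}.
\end{equation}
\end{theo}

The two entries of \eqref{e:E} resemble the two estimates of Galkowski and Toth \cite{GT}, whom we follow in phrasing the bound in terms of concentration. They write the value of an eigenfunction as an oscillatory integral and apply Cauchy--Schwarz to two parts of it, gaining from small volume on one part and from small mass on the other. Maximal size is then possible only at an intermediate degree of concentration.

In our setting, take $B\asymp T$ and $\|f_j\|=1$, so that convexity corresponds to $E(M)\asymp T$. The first entry of \eqref{e:E} records the volume of a strip of width $M/T$, and it gains at coarse resolution. The second records the $L^2$ mass of the Wigner distributions, and by \eqref{e:moyal} it gains at fine resolution. The two balance at $M=T^{2/3}$, which gives the exponent $5/3$. Section~\ref{s:example} shows that this intermediate case occurs for general $f_j$. Hecke--Maass forms are too diffuse for it: their normalized concentration is at most about $M^{1/2}$ (Lemma~\ref{l:diffuse}), which gives the exponent $3/2$.

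\begin{rem}
Theorem~\ref{t:hecke} saves nothing when $|t_1+t_2-t_3|\le T^{o(1)}$. That range contains the case of $\phi_1$ fixed and $\phi_2=\phi_3$, which governs the rate in quantum unique ergodicity. We do not treat holomorphic forms or varying level.
\end{rem}

\subsection{Relation with previous results}
With $\phi_1,\phi_2$ fixed, Bernstein and Reznikov \cite{BR10} proved the bound $T^{5/3+\ep}$ on compact surfaces. Theorem~\ref{t:compact} extends their exponent to three varying forms. Blomer, Jana and Nelson \cite{BJN} obtained the Weyl bound $T^{4/3+\ep}$ with two forms fixed; see \cite{Adve} for cocompact lattices. In that special case their results are stronger than ours.

Level aspect bounds go back to Venkatesh \cite{Ve}; see also \cite{MV}. Hu, Michel and Nelson \cite{HMN} take up the problem of joint variation and of conductor dropping. Their main theorem keeps the archimedean parameters bounded and requires two of the finite conductors to be coprime. Nelson's bounds for standard $L$-functions \cite{Ne} do not cover a general triple product, which is not known to be automorphic on $GL_8$. We know of no earlier subconvex bound for three unrelated forms on $SL_2(\Z)$ with comparable spectral parameters.

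For the cubic moment of one Hecke--Maass form, Watson \cite{Wa} obtained $T^{-1/6+\ep}$ from the factorization of the $L$-function, and Huang \cite{Hu} proved power decay with a smooth weight. Recently Wang and Zhang \cite{WZ} studied weighted cubic moments on general surfaces by oscillatory integral methods. They show in particular that these moments tend to zero if the curvature is nonzero almost everywhere on the set where the weight is nonzero. We claim no novelty for the case $\phi_1=\phi_2=\phi_3$ of Theorem~\ref{t:compact}.

Several ingredients of the proof are borrowed. The model trilinear functional and the averaging of Sobolev norms are from \cite{BR04,BR02}. Integrating automorphic distributions against an invariant kernel is the method of Miller and Schmid \cite{MS}. Ki \cite{Ki} used the fourth moment of Hecke eigenvalues to bound $L^4$ norms, and Lemma~\ref{l:diffuse} uses it in the same spirit. Applying Cauchy--Schwarz in one function and then splitting according to the distance from the diagonal is the method of \cite{LiC,GX} for oscillatory forms of convolution type. For a fixed nondegenerate analytic phase in three variables, Christ \cite{Ch} proved trilinear $L^2$ decay with an unspecified exponent greater than $1/2$. Theorem~\ref{t:main} gives the sharp exponent for the phase $S$, remains uniform as $S$ degenerates, and keeps track of concentration.

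\section{From Theorem~\ref{t:main} to triple products}

We may assume that $T$ is large. A quantity is \emph{negligible} if it is $O_{K,\ep}(T^{-K})$ for every $K$. In this section $A\lessapprox A'$ means $A\lesssim_\ep T^{C\ep}A'$ with $C$ absolute. We write $e(x)=e^{2\pi ix}$ and
$$N_1=\gamma,\qquad N_2=N_3=\beta.$$
Thus $t_j\le N_j$. Since $\rho^{-1}\le B/\rho\le\gamma$, we also have
\begin{equation}\label{e:dV}
|\partial_x^{i}\partial_y^{j}\partial_z^{k}V|\lesssim_{i,j,k}\rho^{-1/2}N_1^iN_2^jN_3^k.
\end{equation}

\subsection{The model functional}
Let $G=PGL_2(\R)$. Let $\Gamma$ be $PGL_2(\Z)$ for Theorem~\ref{t:hecke} and the fundamental group of $\Sigma$ for Theorem~\ref{t:compact}. The form $\phi_j$ generates an irreducible subrepresentation of $L^2(\Gamma\backslash G)$. This is the image, under an equivariant isometry $\iota_j$, of the principal series
$$\pi_j(g)v(x)=\sgn(\det g)^{\nu_j}|(g^{-1})'(x)|^{1/2-it_j}v(g^{-1}x),\qquad v\in L^2(\R).$$
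Here $\nu_j\in\{0,1\}$ is the parity of $\phi_j$ in the modular case, and $\nu_j=0$ in the compact case. The vectors
$$e_m(x)=\pi^{-1/2}(1+x^2)^{-1/2+it_j}e^{2im\arctan x},\qquad m\in\Z,$$
form an orthonormal basis, and $e_0$ corresponds to $\phi_j$.

For smooth vectors put $D_j^g(v)=\iota_j(v)(g)$. Then $D_j^g$ depends only on $\Gamma g$, and $D_j^{gh}=D_j^g\circ\pi_j(h)$. By compactness or cuspidality, these functionals are equicontinuous in $v$ as $g$ varies. Hence
$$\mc P(W)=\int_{\Gamma\backslash G}(D_1^g\otimes D_2^g\otimes D_3^g)(W)\,dg$$
is a continuous invariant functional on smooth sections over $(\mathbb P^1)^3$, and in particular on $C_c^\infty(\R^3)$.

With $\nu=\nu_1+\nu_2+\nu_3$ and $\Pi=(x-y)(y-z)(z-x)$, put
$$\ell(W)=\int_{\R^3}\mathsf KW,\qquad \mathsf K=(\sgn\Pi)^\nu|\Pi|^{-1/2}e^{-iS}.$$
The integral converges absolutely. It is invariant because $|gx-gy|^2=|g'(x)g'(y)||x-y|^2$ and $(\alpha+\gamma,\alpha+\beta,\beta+\gamma)=(2t_1,2t_2,2t_3)$. We use three published facts, in which $c$ denotes positive constants depending only on the normalization of measures.

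\begin{itemize}
\item[(a)] Continuous $G$-invariant trilinear forms on $\pi_1\times\pi_2\times\pi_3$ are unique up to scalars \cite{Lo}. Thus $\mc P=d\,\ell$ for some $d\in\mathbb C$.
\item[(b)] If $\nu$ is even, then $|\ell(e_0\otimes e_0\otimes e_0)|^2=c\,\mc G$ \cite{BR04}. If $\nu$ is odd, this value is zero by symmetry.
\item[(c)] In the modular case, Ichino's formula \cite{Ic} states that for finite linear combinations $W$ of tensor products of the $e_m$,
$$|\mc P(W)|^2=c\,\frac{L(\frac12,\phi_1\times\phi_2\times\phi_3)}{\prod_jL(1,\Ad\phi_j)}\int_G\langle gW,W\rangle\,dg.$$
The $L$-functions here have no archimedean factors.
\end{itemize}

The integral in (c) equals $c|\ell(W)|^2$. Indeed, $G$ acts simply transitively on triples of distinct points of $\mathbb P^1$, and Haar measure corresponds to $dm=|\mathsf K|^2dx\,dy\,dz$. Write $W=\overline{\mathsf K}F$. Then $F\in L^1(dm)$, $\ell(W)=\int F\,dm$, and $\langle gW,W\rangle=\int F(g^{-1}p)\overline{F(p)}\,dm(p)$. Fubini's theorem and the unimodularity of $G$ give the claim.

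Since $T^{-\ep}\lesssim L(1,\Ad\phi_j)\lesssim T^\ep$ \cite{HL,LiN}, we conclude that
\begin{equation}\label{e:d}
\Big|\int\phi_1\phi_2\phi_3\Big|^2\lesssim|d|^2\mc G,\qquad L(\tfrac12,\phi_1\times\phi_2\times\phi_3)\lessapprox|d|^2,
\end{equation}
the second bound being for the modular case. On the support of $V$ the product $\mathsf KV$ has constant sign and $|\Pi|\asymp\rho$. Therefore $|\ell(V)|\asymp1$, and
\begin{equation}\label{e:dD}
|d|\lesssim\int_{\Gamma\backslash G}|D^g(V)|\,dg,\qquad D^g:=D_1^g\otimes D_2^g\otimes D_3^g.
\end{equation}

\subsection{Closed surfaces}
Use \eqref{e:moyal} and $\min(A,A')\le A^{1/3}A'^{2/3}$ in Theorem~\ref{t:main}. This gives, for all $f_j$,
\begin{equation}\label{e:universal}
|\mc T(f_1,f_2,f_3)|^2\lessapprox(\beta\gamma\rho)^{-2/3}\prod_j\|f_j\|^2.
\end{equation}

\begin{proof}[Proof that Theorem~\ref{t:main} implies Theorem~\ref{t:compact}]
Consider the squared Sobolev norm $\sum_m(1+m^2/N_j^2)|\langle v,e_m\rangle|^2$. In the coordinate $\arctan x$, the operator $\pi_j(h)$ is composition with a diffeomorphism of the circle, followed by multiplication by the power $\frac12-it_j$ of its Jacobian. Since $t_j\le N_j$, it is bounded for this norm, uniformly in $t_j$ and for $h$ in a compact set.

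The squared dual norm of $D_j^g$ is
$$q_j(g)=\sum_m(1+m^2/N_j^2)^{-1}|D_j^g(e_m)|^2.$$
By the preceding paragraph and compactness, $\sup q_j\lesssim\inf q_j$. As $\iota_j$ is an isometry, $\int_{\Gamma\backslash G}q_j\lesssim N_j$. Thus $q_j(g)\lesssim N_j$ for all $g$, and
$$f_j=\sum_{|m|\le T^\ep N_j}D_j^g(e_m)\,\overline{e_m}\qquad\text{satisfies}\qquad\|f_j\|^2\lessapprox N_j.$$
By \eqref{e:dV} and integration by parts,
$$|\langle V,e_{m_1}\otimes e_{m_2}\otimes e_{m_3}\rangle|\lesssim_K\rho^{-1/2}\prod_j(1+|m_j|/N_j)^{-K}.$$
So $D^g(V)-\mc T(f_1,f_2,f_3)$ is negligible. Now \eqref{e:dD} and \eqref{e:universal} give
$$|d|^2\lessapprox(\beta\gamma\rho)^{-2/3}\gamma\beta^2=\beta^{4/3}\gamma^{2/3}B^{-1/3},$$
and \eqref{e:d} completes the proof.
\end{proof}

\subsection{The modular surface}
Let $\Gamma=PGL_2(\Z)$. On $C_c^\infty(\R)$, the functional $D_j^1$ is a periodic distribution. By cuspidality it has no constant term, so
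$$D_j^1=\sum_{n\ne0}c_j(n)e(nx).$$
We claim that for all $X>0$,
\begin{equation}\label{e:fourth}
\sum_{0<|n|\le X}\big(|c_j(n)|^2+|c_j(n)|^4\big)\lesssim_\ep X^{1+\ep}T^\ep.
\end{equation}

For $v\in C_c^\infty(\R)$ put $\check v(\xi)=\int v(x)e(x\xi)\,dx$. The first Whittaker function of $\iota_j(v)$, evaluated at $\operatorname{diag}(y,1)$, has modulus $|c_j(1)||y|^{1/2}|\check v(y)|$. Its norm in $L^2(dy/|y|)$ is therefore $|c_j(1)|\|v\|$. The Rankin--Selberg norm formula \cite[\S2.2]{MV} says that $\|\iota_j(v)\|^2$ is $cL(1,\Ad\phi_j)$ times the square of that norm. Hence $|c_j(1)|\lesssim T^\ep$. The Hecke relations give $|c_j(n)|=|c_j(1)\lambda_j(|n|)|$, where $\lambda_j(n)$ are the Hecke eigenvalues.

Let $A(n)$ be the Dirichlet coefficients of $L(s,\Ad\phi_j)=\zeta(2s)\sum\lambda_j(n^2)n^{-s}$. The adjoint lift is cuspidal on $GL_3$ \cite{GJ}, so $\sum|A(n)|^2n^{-1-\ep}\lesssim_\ep T^\ep$ by the Rankin--Selberg bound of \cite{LiN}. Moreover
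$$\lambda_j(n)^2=\sum_{m\mid n}\lambda_j(m^2)=\sum_{m\mid n}\sum_{k^2\mid m}\mu(k)A(m/k^2).$$
Cauchy--Schwarz and the divisor bound give $\sum|\lambda_j(n)|^4n^{-1-\ep}\lesssim_\ep T^\ep$, which proves \eqref{e:fourth}.

Next we expand $D_j^g$ for general $g$. The quotient $\Gamma\backslash G$ is covered by the elements
$$g(x)=u+Hk(x),\qquad|u|\le\tfrac12,\quad H\ge\tfrac{\sqrt3}2,\quad k\in SO(2),$$
with Haar measure $H^{-2}du\,dH\,dk$. Put $(P_1,P_2,P_3)=(0,-\rho,2)$ and $I_j=[P_j-\frac14,P_j+\frac14]$. On the support of $V$, the $j$th coordinate is within $\frac15$ of $P_j$. Call $j$ \emph{bad} for $g$ if the pole of $k$ is within $\frac12$ of $P_j$, and \emph{good} otherwise. At most two indices are bad.

\begin{lem}\label{l:chart}
Put $\eta_j=H$ if $j$ is good and $\eta_j=H^{-1}$ if $j$ is bad. There is $h_j\in\Gamma g$ such that, uniformly on $I_j$, we have $h_j'\asymp\eta_j$ and $|h_j^{(i)}|\lesssim_i\eta_j$ for $i\ge1$. On $C_c^\infty(I_j)$,
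\begin{equation}\label{e:expansion}
D_j^g=h_j'(x)^{1/2+it_j}\sum_{n\ne0}c_j(n)e(nh_j(x)).
\end{equation}
\end{lem}

\begin{proof}
If $j$ is good, take $h_j=g$. If $j$ is bad, let $p$ be the pole, so that $g(x)=g(\infty)-H(1+p^2)/(x-p)$. Let $m$ be an integer nearest to $g(\infty)$, and take
$$h_j(x)=\frac{-1}{g(x)-m}=\frac1H\cdot\frac{x-p}{1+p^2-w(x-p)},\qquad w=\frac{g(\infty)-m}H.$$
On $I_j$ we have $|w(x-p)|\le\frac1{\sqrt3}\cdot\frac34<\frac12$, which gives the derivative bounds. Formula \eqref{e:expansion} is $D_j^g=D_j^1\circ\pi_j(h_j)$ after a change of variable.
\end{proof}

Insert \eqref{e:expansion} in $D^g(V)$. By \eqref{e:dV} and integration by parts, the term with indices $(n_1,n_2,n_3)$ is
$$O_K\Big(\rho^{-1/2}\prod_j|c_j(n_j)|\,\eta_j^{1/2}(1+|n_j|\eta_j/N_j)^{-K}\Big).$$
Suppose $H\ge T^2$. The sum over $n_j\neq0$ is $O(H^{1-K/2})$ for a good index and $O(H^4)$ for any index. Since some index is good, $D^g(V)=O(1)$.

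Suppose from now on that $H\le T^2$. Let $\chi_j\in C_c^\infty(I_j;[0,1])$ be a translate of a fixed bump function, equal to $1$ within $\frac15$ of $P_j$. The same estimate shows that $D^g(V)-\mc T(f_1,f_2,f_3)$ is negligible, where
$$f_j(x)=\chi_j(x)h_j'(x)^{1/2+it_j}\sum_{0<|n|\le T^\ep N_j/\eta_j}c_j(n)e(nh_j(x)).$$

\begin{lem}\label{l:diffuse}
Put $H_j=1+\eta_j^{-1}$. For $1\le M\le T^\ep N_j$,
$$\|f_j\|^2\lessapprox N_jH_j,\qquad\mc C_{N_j}(f_j;M)\lessapprox M^{1/2}N_jH_j.$$
\end{lem}

\begin{proof}
Drop the index $j$, and set $c(n)=0$ outside the range of summation. We may assume $\eta\le T^\ep N$, since otherwise $f=0$. The substitution $w=h(x)$, Parseval's identity and \eqref{e:fourth} give $\|f\|^2\lessapprox(1+\eta)N/\eta$. This is the first bound.

For the second, write $w=h(x)$ and $w'=h(x)-h(x-\tau)$. Then
\begin{multline*}
f(x)\overline{f(x-\tau)}=\chi(x)\chi(x-\tau)\big(h'(x)h'(x-\tau)\big)^{1/2}\Big(\frac{h'(x)}{h'(x-\tau)}\Big)^{it}\\
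\times\sum_{l,n}c(n+l)\overline{c(n)}\,e(lw+nw').
\end{multline*}
Let $|\tau|\le M/N$. In each term, an $x$-derivative of the factors other than $e(lw)$ costs $O(1+(t+|n|\eta)|\tau|)=O(T^\ep M)$. Integration by parts shows that the terms with $|l|\eta>T^{2\ep}M$ contribute negligibly to the Fourier transform at $|\xi|\le M$.

Let $Z(w,w')$ be the double sum restricted to $|l|\le T^{2\ep}M/\eta$. It is periodic in both variables. By Parseval's identity, Cauchy--Schwarz and \eqref{e:fourth},
$$\int_{[0,1]^2}|Z|^2=\sum_{|l|\le T^{2\ep}M/\eta}\sum_n|c(n+l)c(n)|^2\lessapprox\Big(1+\frac M\eta\Big)\frac N\eta.$$
The map $(x,\tau)\mapsto(w,w')$ is injective with Jacobian $h'(x)h'(x-\tau)$. Its relevant image lies in a rectangle with sides $O(\eta)$ and $O(\eta M/N)$. Plancherel's theorem in $x$ therefore gives, up to a negligible error,
$$\mc C_N(f;M)^2\lessapprox N(1+\eta)\Big(1+\frac{\eta M}N\Big)\Big(1+\frac M\eta\Big)\frac N\eta.$$
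For $\eta\le1$ this is $\lessapprox N^2M\eta^{-2}$. For $1\le\eta\le T^\ep N$ it is
$$\lesssim N^2\big(1+M/\eta+\eta M/N+M^2/N\big)\lessapprox N^2M.\qedhere$$
\end{proof}

\begin{proof}[Proof that Theorem~\ref{t:main} implies Theorem~\ref{t:hecke} and Corollary~\ref{c:cubic}]
By Lemma~\ref{l:diffuse} and the second entry of \eqref{e:E}, for $M\le\gamma\rho$ we have
$$E(M)\lessapprox(M/\rho)^{1/2}\beta\gamma H_1H_2\le\gamma^{1/2}\beta\gamma H_1H_2.$$
At most two indices are bad, so $H_1H_2H_3\lesssim H^2$. Theorem~\ref{t:main} now gives $|D^g(V)|^2\lessapprox\beta\gamma^{1/2}H^2$ for $H\le T^2$. By \eqref{e:dD},
$$|d|\lessapprox1+\beta^{1/2}\gamma^{1/4}\int_{\sqrt3/2}^{T^2}\frac{dH}H\lessapprox T^{1/2}\gamma^{1/4}.$$
The theorem and the corollary follow from \eqref{e:d}, \eqref{e:gamma} and $Q\lesssim T^8$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

We may again take $T$ large. We need a variant of H\"ormander's $L^2$ estimate \cite{Ho} with one fibre variable.

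\begin{lem}\label{l:FIO}
Let $\Omega\subset\R^2\times\R^2\times\R$ be bounded, open and convex, and let $A\in C_c^\infty(\Omega)$. Let $\Psi$ be real and smooth on $\Omega$ with bounded derivatives. Suppose that, for points of $\Omega$,
\begin{equation}\label{e:inj}
|\nabla_{v,z}\Psi(u,v,z)-\nabla_{v,z}\Psi(u',v,z')|\ge c\,(|u-u'|+|z-z'|).
\end{equation}
Then for $\Lambda\ge1$, the operator $\mc S$ on $L^2(\R^2)$ with kernel $\int e^{i\Lambda\Psi(u,v,z)}A(u,v,z)\,dz$ has norm $O(\Lambda^{-3/2})$. The constant depends only on $c$, the diameter of $\Omega$, and bounds for finitely many derivatives of $\Psi$ and $A$.
\end{lem}

\begin{proof}
The kernel of $\mc S\mc S^*$ is
$$\int\Big(\iint e^{i\Lambda(\Psi(u,v,z)-\Psi(u',v,z-w))}A(u,v,z)\overline{A(u',v,z-w)}\,dv\,dz\Big)dw.$$
Put $D=|u-u'|+|w|$. As a function of $(v,z)$, the difference of phases has gradient at least $cD$, and all its derivatives are $O(D)$. So the inner integral is $O((1+\Lambda D)^{-4})$. The integral of this bound over $(u',w)$, or over $(u,w)$, is $O(\Lambda^{-3})$. Schur's test finishes the proof.
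\end{proof}

\subsection{Decomposition by resolution}
By Cauchy--Schwarz in $z$,
$$|\mc T(f_1,f_2,f_3)|^2\le\|f_3\|^2J,\qquad J=\int\Big|\iint V(x,y,z)f_1(x)f_2(y)\,dx\,dy\Big|^2dz.$$
Put $F_j(x,\tau)=f_j(x)\overline{f_j(x-\tau)}$, so that $\|F_j\|=\|f_j\|^2$. Expanding the square gives
\begin{gather*}
J=\int\mc K(x,\tau,y,\sigma)F_1(x,\tau)F_2(y,\sigma)\,dx\,d\tau\,dy\,d\sigma,\\
\mc K=\int V(x,y,z)\overline{V(x-\tau,y-\sigma,z)}\,dz.
\end{gather*}
We may discard any part of $\mc K$ with negligible $L^2$ norm, since the last term in Theorem~\ref{t:main} absorbs its contribution. The phase in $\mc K$ is $\Phi=S(x,y,z)-S(x-\tau,y-\sigma,z)$, and
\begin{equation}\label{e:Phiz}
\partial_z\Phi=\frac{\gamma\tau}{(z-x)(z-x+\tau)}+\frac{\beta\sigma}{(z-y)(z-y+\sigma)}.
\end{equation}
On the support of the integrand, all four factors in the denominators lie in $[1,4]$, and
\begin{equation}\label{e:supp}
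|x-y-\rho|\le c_0\rho,\qquad|(x-\tau)-(y-\sigma)-\rho|\le c_0\rho.
\end{equation}

Fix $\chi\in C_c^\infty([-2,2];[0,1])$ equal to $1$ on $[-1,1]$. Let $M$ run over $2^k/\rho$ for $k\ge0$. Put $\chi_M(a)=\chi(a)$ if $k=0$, and $\chi_M(a)=\chi(a)-\chi(2a)$ otherwise. Then $J=\sum_MJ_M$, where $J_M$ has the kernel $\chi_M(\gamma\tau/M)\mc K$. There are $O(\log T)$ nonzero terms. Write
$$\theta=\frac M{\gamma\rho},\qquad\Lambda=M\rho=B\theta\ge1.$$

Suppose $k\ge1$ and $\theta\ge8c_0$. Then $|\tau|\ge4c_0\rho$. By \eqref{e:supp}, $\sigma$ has the sign of $\tau$ and $|\sigma|\asymp|\tau|$. Hence \eqref{e:Phiz} has size $\beta|\tau|\gtrsim\beta\rho\ge T^{1/2}$, and its $z$-derivatives are $O(\beta|\tau|)$. Integration by parts shows that these pieces are negligible. All remaining pieces have $1\le M\le\gamma\rho$, so it suffices to prove for them that
\begin{equation}\label{e:goal}
|J_M|\lesssim\frac{T^{3\ep/4}}{\beta\gamma}E(M)+T^{-101}\|f_1\|^2\|f_2\|^2.
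\end{equation}

\subsection{The volume bound}
Define $\mc B_xf(z)=\int V(x,y,z)f(y)\,dy$. Up to bounded multipliers in $y$ and in $z$, its kernel is $\rho^{-1/2}|z-y|^{i\beta}$ on a product of two fixed disjoint intervals. Since $\partial_y\partial_z\log|z-y|\ne0$, H\"ormander's estimate \cite{Ho} gives $\|\mc B_x\|^2\lesssim(\rho\beta)^{-1}$. Now
$$J_M=\iint\chi_M(\gamma\tau/M)f_1(x)\overline{f_1(x-\tau)}\,\langle\mc B_xf_2,\mc B_{x-\tau}f_2\rangle\,dx\,d\tau,$$
and $|\tau|\le2M/\gamma$ on the support. Cauchy--Schwarz in $x$ yields
$$|J_M|\lesssim\frac1{\beta\gamma}\cdot\frac M\rho\,\|f_1\|^2\|f_2\|^2.$$
This is \eqref{e:goal} for the first entry of \eqref{e:E}.

\subsection{Microlocalization of the Wigner distributions}
By \eqref{e:Phiz} and \eqref{e:supp},
$$\partial_z\Phi=\frac{\gamma\tau+\beta\sigma}{(z-y)(z-y+\sigma)}+O(\gamma|\tau|\rho).$$
The remainder and its $z$-derivatives are $O(\Lambda)$, with constants independent of $c_0$. So there is an absolute $L\ge1$ such that $|\partial_z\Phi|\asymp|\gamma\tau+\beta\sigma|$ whenever $|\gamma\tau+\beta\sigma|\ge L\Lambda$. Set
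$$R=L\quad\text{if }\Lambda\ge T^{\ep/4},\qquad R=LT^{\ep/4}\quad\text{otherwise}.$$
Since $R\Lambda\ge T^{\ep/4}$, integration by parts in $z$ allows us to replace the kernel of $J_M$ by
$$\mc K_M=\chi\Big(\frac{\gamma\tau+\beta\sigma}{R\Lambda}\Big)\chi_M\Big(\frac{\gamma\tau}M\Big)\mc K.$$
On its support, $|\tau|\le2M/\gamma$ and $|\sigma|\le4RM/\beta$.

With $x_s=x-s\tau$ and $y_s=y-s\sigma$, we have
\begin{equation}\label{e:Phi}
\Phi=\int_0^1\Big(\frac{\alpha(\tau-\sigma)}{x_s-y_s}-\frac{\gamma\tau}{z-x_s}-\frac{\beta\sigma}{z-y_s}\Big)ds.
\end{equation}
Here $x_s-y_s\asymp\rho$ and $|\alpha(\tau-\sigma)|\lesssim\rho^2RM$. Since $\rho^{-1}\le M$, it follows that
$$|\partial_x^i\partial_y^j\mc K_M|\lesssim_{i,j}\rho^{-1}(RM)^{i+j}.$$
Thus the part of $\mc K_M$ with frequency greater than $T^\ep M$ in $x$ or in $y$ is negligible. We may therefore replace $F_j$ by $F_j^\flat$, obtained by restricting its frequency in the first variable to $[-T^\ep M,T^\ep M]$ and its second variable to $[-T^\ep M/N_j,T^\ep M/N_j]$. By definition,
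\begin{equation}\label{e:flat}
\|F_j^\flat\|=(2\pi N_j)^{-1/2}\,\mc C_{N_j}(f_j;T^\ep M),\qquad N_1=\gamma,\quad N_2=\beta.
\end{equation}
Hence \eqref{e:goal} for the second entry of \eqref{e:E} follows from the operator bound
\begin{equation}\label{e:op}
\|\mc K_M\|_{L^2(dy\,d\sigma)\to L^2(dx\,d\tau)}\lesssim T^{3\ep/4}(\beta\gamma\Lambda)^{-1/2}.
\end{equation}

\subsection{Further localization and the proof of \eqref{e:op}}\label{s:further}
Put $a=\gamma\tau/M$, $b=\beta\sigma/M$ and $q=\gamma/\beta\le1$. For $x_0,a_0\in\rho\Z$ introduce the variables
$$x=x_0+\rho X,\qquad y=x_0+\rho Y,\qquad a=a_0+\rho a',\qquad b=-a_0+\rho b',$$
and write $U=X-Y$. Take $\zeta\in C_c^\infty((-1,1))$ whose integer translates sum to $1$. Decompose $\mc K_M$ into the pieces $\zeta(X)\zeta(a')\mc K_M$. Since $\gamma\tau+\beta\sigma=\Lambda(a'+b')$, each piece is supported where
$$|X|\le1,\qquad|a'|\le1,\qquad|Y|\le3,\qquad|b'|\le2R+1.$$
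As $(x_0,a_0)$ varies, these regions have overlap $O(1)$ in $(x,\tau)$ and $O(R)$ in $(y,\sigma)$.

Each piece equals $\rho^{-1}\int e^{i\Phi}A\,dz$, where
\begin{multline*}
A=\zeta(X)\zeta(a')\chi_M(a)\chi\Big(\frac{a'+b'}R\Big)\kappa(x)\kappa(x-\rho\theta a)\\
\times\kappa(U-1)\kappa\big(U-1-\theta(a-qb)\big)\kappa(z-2)^2.
\end{multline*}
All derivatives of $A$ in $(X,a',Y,b',z)$ are uniformly bounded. Let $\mc S$ be the operator from $L^2(dY\,db')$ to $L^2(dX\,da')$ with kernel $\int e^{i\Phi}A\,dz$. We have $dx\,d\tau=(\rho\Lambda/\gamma)\,dX\,da'$ and $dy\,d\sigma=(\rho\Lambda/\beta)\,dY\,db'$. Cauchy--Schwarz over the pieces gives
\begin{equation}\label{e:scale}
\|\mc K_M\|\lesssim R^{1/2}\Lambda(\beta\gamma)^{-1/2}\sup_{x_0,a_0}\|\mc S\|.
\end{equation}

If $\Lambda<T^{\ep/4}$, we use the Hilbert--Schmidt bound $\|\mc S\|\lesssim R^{1/2}$. Then \eqref{e:op} follows, because $R\Lambda\lesssim T^{5\ep/8}\Lambda^{-1/2}$.

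Suppose instead that $\Lambda\ge T^{\ep/4}$. Then $R=L$, $\theta<8c_0$, and $\frac12\le|a|\le2$ on the support. Also $B>1$, so $\alpha=\varsigma\gamma\rho^2$ with $\varsigma=\pm1$. By \eqref{e:scale} it suffices to show that $\|\mc S\|\lesssim\Lambda^{-3/2}$.

Formula \eqref{e:Phi} becomes $\Phi=\Lambda\Psi$, where
$$\Psi=\int_0^1\Big(\frac{\varsigma(a-qb)}{U_s}-\frac{a'+b'}{z-y_s}-\frac{aU_s}{(z-x_s)(z-y_s)}\Big)ds,$$
with $U_s=U-s\theta(a-qb)$, $x_s=x-s\rho\theta a$ and $y_s=y-s\rho\theta qb$. We regard $\Psi$ as a function of $(X,a',Y,b',z)$ and of the independent parameters $(\rho,q,x_0,a_0,\theta)$. It is smooth near the compact set $\mc Z$ defined by $\theta=0$ and
\begin{equation}\label{e:Z}
\begin{gathered}
\rho,q\in[0,1],\qquad|X|,|a'|\le1,\qquad|b'|\le2L+1,\\
\tfrac12\le|a|\le2,\qquad|x|,\ |U-1|,\ |z-2|\le\tfrac1{10}.
\end{gathered}
\end{equation}
The set $\mc Z$ does not depend on $c_0$, and it includes the limiting values $\rho=0$ and $q=0$.

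We claim that at each point of $\mc Z$, either $\Psi_z\ne0$ or the Jacobian matrix $\mc M$ of $(\Psi_Y,\Psi_{b'},\Psi_z)$ with respect to $(X,a',z)$ is invertible. Put $p=(z-x)^{-1}$ and $r=(z-y)^{-1}$, so that $p-r=\rho Upr$. At $\theta=0$,
$$\rho\Psi=\frac{\varsigma\rho(a-qb)}U-ap-br.$$
Differentiating for $\rho>0$, and extending to $\rho=0$ by continuity, we find
\begin{gather*}
\Psi_Y=\frac{\varsigma(a-qb)}{U^2}-br^2,\qquad\Psi_{b'}=-\frac{\varsigma\rho q}U-r,\\
\rho\Psi_z=ap^2+br^2,\qquad\rho\Psi_{zz}=-2(ap^3+br^3).
\end{gather*}
With rows indexed by $X,a',z$,
$$\mc M=\begin{pmatrix}
-2\varsigma(a-qb)U^{-3}&\varsigma\rho qU^{-2}&2ap^3\\
\varsigma\rho U^{-2}&0&p^2\\
2br^3&r^2&\Psi_{zz}
\end{pmatrix}.$$
If $\Psi_z=0$, then $br^2=-ap^2$ and $\rho\Psi_{zz}=-2a\rho Up^3r$. Expanding along the first row,
\begin{align*}
\det\mc M&=\frac{2\varsigma ap^2}{U^3}\Big(r^2+qp^2+\varsigma q\rho^2pr-qp(p-r)+r(p-r)\Big)\\
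&=\frac{2\varsigma ap^3r}{U^3}\,(1+q+\varsigma q\rho^2).
\end{align*}
The last factor is at least $1$, which proves the claim. For the actual parameters, this factor equals $(t_1+t_2+t_3)/\beta$.

Now cover $\mc Z$ by finitely many small balls in the space of variables and parameters. Choose them so that on each ball, either $|\Psi_z|$ is bounded below, or $\mc M$ differs from a fixed invertible matrix by less than half the least singular value of that matrix. Take a subordinate partition of unity with sum $1$ near $\mc Z$. There is an absolute $\theta_0>0$ such that the sum is $1$ wherever \eqref{e:Z} holds and $0\le\theta\le\theta_0$. We fix
$$c_0=\min(\theta_0/8,\ 1/10).$$
The partition then covers the support of $A$.

On a ball of the first kind, integration by parts in $z$ bounds the kernel by $O(\Lambda^{-2})$. On a ball of the second kind, \eqref{e:inj} holds with $u=(X,a')$ and $v=(Y,b')$, uniformly in the parameters, so Lemma~\ref{l:FIO} applies. Thus $\|\mc S\|\lesssim\Lambda^{-3/2}$. This proves \eqref{e:op}, hence \eqref{e:goal}, and hence Theorem~\ref{t:main}.\qed

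\section{The example of three chirps}\label{s:example}

We show that the power of $T$ in \eqref{e:universal} is sharp. Information beyond the $L^2$ norms of the $f_j$ is therefore needed for this method to pass the exponent $5/3$.

Take $t_1=t_2=t_3=T$. Then $\rho=1$ and $S=TS_0$ with $S_0$ fixed. At $P=(0,-1,2)$, the mixed derivatives $\partial_x\partial_yS_0$, $\partial_x\partial_zS_0$, $\partial_y\partial_zS_0$ equal $1,\frac14,\frac19$. These are the off-diagonal entries of $l\otimes l$ for $l=(\frac32,\frac23,\frac16)$. So there are quadratic polynomials $q_j$ of one variable with
$$S_0(P+w)-\sum_jq_j(w_j)=\tfrac12(l\cdot w)^2+O(|w|^3).$$
Let $r=cT^{-1/3}$ with $c>0$ small and fixed, and define
$$f_j(P_j+w)=e^{-iTq_j(w)}\kappa(w/r).$$
Then $\|f_j\|^2\asymp r$, and
$$\mc T(f_1,f_2,f_3)=r^3\int_{\R^3}e^{iTr^2(l\cdot W)^2/2}A_T(W)\,dW.$$
The amplitudes $A_T$ are bounded in $C_c^\infty$ and equal $\kappa(0)^3\prod_j\kappa(W_j)+O(c^3+r)$. Since $Tr^2\to\infty$, stationary phase in the variable $l\cdot W$ gives $|\mc T(f_1,f_2,f_3)|\asymp r^2T^{-1/2}$. Therefore
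$$|\mc T(f_1,f_2,f_3)|^2\asymp T^{-4/3}\prod_j\|f_j\|^2,$$
which matches \eqref{e:universal} up to $T^\ep$.

The Wigner distribution of each $f_j$ occupies a slanted box with sides $T^{-1/3}$ and $T^{-2/3}$. The shorter side corresponds to the resolution $M=T^{2/3}$ at which the two bounds balance. By Lemma~\ref{l:diffuse}, a Hecke--Maass form cannot have this profile.

\end{document}
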